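\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tabularx}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Arel}{A_{rel}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\title{A Mountain-Pass Theorem in the Gaps of Area-Minimizing Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every metric on a torus of dimension at least three, each gap of the area-minimizing lamination in an irrational direction contains a complete non-compact minimal hypersurface of Morse index at most one that is not area-minimizing. This is the analog of Mather's minimax orbit. Non-minimizing hypersurfaces in the gaps were previously known for generic metrics in dimensions three to seven.
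\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
An open subset $E$ of a Riemannian manifold $N^{n+1}$ is a \emph{minimizer} if no compactly supported modification decreases its perimeter. Its boundary is then a \emph{minimal hypersurface}, by which we mean a properly embedded stationary hypersurface that is smooth off a closed set of dimension at most $n-7$. Minimizers $E_-\subsetneq E_+$ are \emph{adjacent} if no other minimizer lies between them. In this case $\Omega=E_+\setminus\overline{E_-}$ is their \emph{gap}.

Gaps arise in the Aubry--Mather theory of hypersurfaces. Let $(M^{n+1},g)$ be closed and connected, let $\alpha\in H^1(M;\Real)$ be non-zero, and let $N\to M$ be the cover with $\pi_1(N)=\ker\alpha$. A set $E\subset N$ is \emph{Birkhoff} if $E\subset\tau E$ for every deck transformation $\tau$ with $\alpha(\tau)>0$. An \emph{$\alpha$-minimizer} is a Birkhoff minimizer other than $\emptyset$ and $N$. Such sets always exist \cite{AB,CdlL}. On a torus they are totally ordered, so their boundaries form a lamination \cite{CGN}. For a flat metric this is a foliation by hyperplanes, but in general it has gaps.

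For twist maps of the annulus, Mather \cite{Mather} showed that a gap in the set of minimizing orbits of irrational rotation number is crossed by a non-minimizing orbit of minimax type. The problem we address is whether the same is true of minimal hypersurfaces. Nguyen \cite{Nguyen} recently proved that it is for \emph{generic} metrics on tori of dimension between $3$ and $7$. We remove both restrictions.

Call $\alpha$ \emph{irrational} if its periods are dense in $\Real$, and \emph{non-singular} if it contains a nowhere vanishing closed one-form. Every non-zero class on a torus is non-singular, as is every class in a fibered cone of a three-manifold.

\begin{thm}\label{MainThm}
Let $n\geq2$, let $g$ be any smooth metric on $M^{n+1}$, and let $\alpha$ be irrational and non-singular. Suppose $x\in N$ does not lie on the boundary of an $\alpha$-minimizer. Then $x$ lies in the gap $\Omega$ of two adjacent $\alpha$-minimizers $E_-\subset E_+$, and there is a Birkhoff set $E_0$ with $E_-\subset E_0\subset E_+$ so that:
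\begin{enumerate}
\item $\partial E_0$ is a minimal hypersurface that meets $\Omega$ and has no compact component;
\item $\partial E_0$ has Morse index at most one;
\item $E_0$ is not a minimizer.
\end{enumerate}
\end{thm}

In the classical setting of a periodic metric we can say more.

\begin{cor}\label{TorusCor}
Suppose, in addition, that $M=\Real^{n+1}/\mathbb Z^{n+1}$ and $\alpha=[\omega\cdot dx]$, where $\omega$ has rationally independent coordinates. Then $\partial E_0\subset\Real^{n+1}$ is connected, is contained in $\Omega$, stays a bounded distance from $\omega^\perp$, and projects injectively to $M$.
\end{cor}

Both results come from a mountain-pass theorem that involves no group action. It is stated using the \emph{relative area} $\Arel[F]$, which is the renormalized difference of the perimeters of $F$ and $E_-$; see Section \ref{RelSec}.

\begin{thm}\label{PassThm}
For $n\geq 2$, let $N^{n+1}$ be complete, connected, non-compact and of bounded geometry, with $H_n(N;\mathbb Z_2)=0$. Let $E_-\subset E_+$ be adjacent minimizers whose gap $\Omega$ has finite volume. Then there is a set $E_0$ with $E_-\subset E_0\subset E_+$ and $0<\Arel[E_0]<\infty$ that satisfies Items (1)--(3) of Theorem \ref{MainThm}.
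\end{thm}

We do not treat rational classes, whose leaves are closed and need no renormalization. Nor do we claim that $\Arel[E_0]$ equals a prescribed min-max value.

\subsection{Overview of the proof of Theorem \ref{PassThm}}
The guiding idea is due to Bernstein and Wang \cite{BW}, who find a self-expander between two ordered, strictly stable ones with the same asymptotic cone. The region between the two is thin at infinity, so a relative functional is finite and almost monotone in the radius, and one can run a mountain-pass argument for it. A lower bound under a volume constraint separates the two endpoints, barriers confine the limit, and finiteness of the relative functional forces multiplicity one. We use each of these steps, with the finite volume of the gap playing the role of thinness. In Aubry--Mather theory the corresponding renormalized energy goes back to \cite{Mather} and was brought into Almgren--Pitts theory in \cite{Nguyen}. For non-parametric problems and lattice models see \cite{Moser,Bangert,dlLV}.

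Our setting differs from that of \cite{BW} in two ways. First, $\partial E_\pm$ may be degenerate and singular, and the gap narrows at no definite rate. Second, while there are no closed self-expanders, a gap may contain many closed minimal hypersurfaces. A min-max limit could therefore be $\partial E_-$ plus a closed hypersurface, which is not the analog of a minimax orbit.

We deal with the second point by removing from $\Omega$ a compact set $T$ that contains all its closed minimal hypersurfaces. This is like the trapped region of \cite{HI}; compare also \cite{Song}. Without genericity, $\partial T$ need only minimize area on its outer side. We make it a barrier by adding a small forcing term, which is later sent to zero.

One must still exclude limits such as $\partial E_-+2\partial T$, and loss of energy at infinity. To do so we work with the Allen--Cahn equation, as in \cite{Guaraco}, and exploit its maximum principle. We construct a supersolution that already fills the far part of the gap and a neighborhood of $\partial T$, and a subsolution with the opposite property. A mountain-pass solution can be chosen that is neither below the first nor above the second, in the spirit of Amann's three solutions theorem \cite{Amann}. Its interface must then visit a fixed compact set disjoint from $T$. Barriers are used to a similar end in \cite{Montezuma}.

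\subsection{Organization}
Section \ref{PrelimSec} collects notation and quoted results. Section \ref{RelSec} introduces the relative area, and Section \ref{HorizonSec} constructs $T$. Section \ref{LowerSec} contains the volume-constrained lower bound. In Section \ref{MinMaxSec} we find mountain-pass solutions on bounded domains, and in Section \ref{LimitSec} we pass to the limit and prove Theorem \ref{PassThm}. Section \ref{ProofSec} deduces the other two results.

\section{Preliminaries}\label{PrelimSec}

\subsection{Basic notions}
Fix a point $o\in N$. We use the following notation.

\medskip
\begin{tabularx}{0.95\textwidth}{lX}
$d_o$, $B_r$ & the distance from $o$, and the ball $\{d_o<r\}$;\\
$\phi_r$ & the cutoff $\min\{1,(r+1-d_o)_+\}$;\\
$\mathcal N_t(Y)$ & the closed $t$-neighborhood of $Y$;\\
$|A|$ & the volume of $A$;\\
$P(A;U)$, $P(A)$ & the perimeter of $A$ in $U$, and in $N$;\\
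$\mathbf v(\Sigma)$ & the multiplicity one varifold of $\Sigma$.
\end{tabularx}
\medskip

\noindent Sets of locally finite perimeter are identified when they differ by a null set. Bounded geometry means that the injectivity radius is positive and that the curvature and its derivatives are bounded.

\subsection{Minimal hypersurfaces}
A relatively closed subset $\Sigma$ of an open set $U$ is a minimal hypersurface in $U$ if its smooth embedded part $\reg\Sigma$ is dense in it, the rest $\sing\Sigma$ has Hausdorff dimension at most $n-7$ (and is empty if $n\leq6$), and $\mathbf v(\Sigma)$ is stationary. Stability and Morse index refer to variations with compact support in $\reg\Sigma$. The following facts are standard; see \cite{Simon} and the sources indicated.
\begin{itemize}
\item[(M1)] If the supports of two stationary integral $n$-varifolds meet in an $\cH^{n-2}$-null set, then they are disjoint \cite{Ilmanen}. With the monotonicity formula and the constancy theorem, this shows that the components of $\Sigma$ form a locally finite family of minimal hypersurfaces with connected regular parts. A stationary integral varifold supported in $\Sigma$ has constant multiplicity on each of them. A component through $x$ has area at least $c>0$ in $B_1(x)$ if this ball lies in $U$. In particular, when $U=N$, non-compact components have infinite area.
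\item[(M2)] A varifold limit of two-sided stable minimal hypersurfaces is supported on a stable minimal hypersurface. A two-sided stable minimal hypersurface is smooth at any point where a ball in its complement touches it \cite{SS}.
\item[(M3)] The boundary of a minimizer $E$ is a stable minimal hypersurface. For $x\in\partial E$ and $r\leq1$ it has area at most $Cr^n$ in $B_r(x)$, and both $E$ and its complement have volume at least $cr^{n+1}$ there. Sequences of minimizers subconverge to minimizers, with local Hausdorff convergence of the boundaries. In Euclidean space $\reg\partial E$ is connected \cite{BG}.
\item[(M4)] If $E$ minimizes perimeter in $U$, then $P(F\cup E;U)\leq P(F;U)$ when $E\setminus F\Subset U$, and $P(F\cap E;U)\leq P(F;U)$ when $F\setminus E\Subset U$. A set with smooth minimal boundary minimizes perimeter in small balls.
\end{itemize}

\begin{lem}\label{MaxLem}
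Let $U\subset N$ be open. Suppose $\partial U$ is a minimal hypersurface, with components $\Sigma_i$, and $U$ lies on just one side of it near each regular point. If $V$ is a stationary integral varifold in $N$ supported in $\overline U$, then
$$V=V'+\sum_i m_i\mathbf v(\Sigma_i),$$
where the $m_i\geq0$ are integers and $V'$ is a stationary integral varifold with $\spt V'\subset U$.
\end{lem}

\begin{proof}
At a point of $\reg\Sigma_i$ the tangent cones of $V$ lie in a half-space, so the density of $V$ is an integer. Let $m_i$ be its least value on $\reg\Sigma_i$. Then $V'=V-\sum m_i\mathbf v(\Sigma_i)$ is a stationary integral varifold whose support omits a point of each $\reg\Sigma_i$. By the maximum principle of Solomon--White \cite{SW}, it omits the whole connected set $\reg\Sigma_i$. By (M1) it also omits $\sing\Sigma_i$.
\end{proof}

\subsection{The Allen--Cahn equation}
Let $W(u)=\frac14(1-u^2)^2$, $\sigma=\int_{-1}^1\sqrt{2W}$ and $e_\eps(u)=\frac\eps2|\nabla u|^2+\frac1\eps W(u)$. For a smooth function $f$ with $|f|\leq1$, consider
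\begin{equation}\label{ACEqn}
\eps\Delta u-\eps^{-1}W'(u)+f=0 .
\end{equation}
The index of a solution is that of the form $\int\eps|\nabla\xi|^2+\eps^{-1}W''(u)\xi^2$ on compactly supported $\xi$.

\begin{thm}\label{ACThm}
Let $U$ be open, let $\eps_k\to0$, and let $u_k$ be functions on $U$ with $|u_k|\leq2$ and $\sup_k\int_Ke_{\eps_k}(u_k)<\infty$ for all compact $K\subset U$. After passing to a subsequence:
\begin{enumerate}
\item $u_k\to2\cdot\mathbf 1_F-1$ in $L^1_{loc}$ and $\sigma^{-1}e_{\eps_k}(u_k)\,d\mathrm{vol}$ converges to a measure $\nu$ that dominates the perimeter measure of $F$.
\item If the $u_k$ solve \eqref{ACEqn} for a fixed $f$, then $\nu=\Vert V\Vert$ for an integral varifold $V$ whose mean curvature is bounded by $C\sup|f|$. Moreover $|u_k|\to1$ locally uniformly off $\spt V$.
\item If also $f=0$ and each $u_k$ has index at most one, then $\spt V$ is a minimal hypersurface in $U$ of Morse index at most one.
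\end{enumerate}
\end{thm}

Item (1) is from \cite{Modica}. Item (2) is from \cite{HT,RT}; see \cite{BeWi} for the Riemannian setting. Item (3) is from \cite{TW,Guaraco,Gaspar,Hiesmayr}. Some of these papers assume a closed manifold, but the proofs are local.

We add an elementary remark. Suppose solutions of \eqref{ACEqn} tend to $-1$ uniformly on an open set. Testing the equation with $\zeta^2(u+1)$ shows that $\nu$ vanishes there. Also, $z=(u+1-\eps)_+$ satisfies $\eps^2\Delta z\geq z$, so it is exponentially small on compact subsets. On such subsets we thus have, for small $\eps$,
\begin{equation}\label{RateEqn}
u\leq-1+\eps^{2/3}.
\end{equation}
The corresponding statements hold when the limit is $+1$.

\subsection{Conventions}\label{ConvSec}
In Sections \ref{RelSec}--\ref{LimitSec} we assume the hypotheses of Theorem \ref{PassThm}, and we fix $\kappa\geq1$ with $\mathrm{Ric}\geq-\kappa$.

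As $H_n(N;\mathbb Z_2)=0$, a compact connected minimal hypersurface $S$ bounds a compact region $Q_S$. Since $\reg S$ is connected, so is the interior of $Q_S$, and so is $U\setminus Q_S$ for any connected open $U\supset Q_S$. The boundary of a minimizer has no compact component $S$, since adding or removing $Q_S$ would decrease the perimeter.

By Lemma \ref{MaxLem}, a component of $\partial E_-$ and a component of $\partial E_+$ either coincide or are disjoint. Near a common component $E_-$ and $E_+$ agree. Let $\Sigma_\pm$ be the union of the components of $\partial E_\pm$ that are not common. Then $\partial\Omega$ is the disjoint union of $\Sigma_-$ and $\Sigma_+$, and all its components are non-compact. It follows that $Q_S\subset\Omega$ whenever $S\subset\Omega$.

Finally, $\mathcal C$ denotes the class of sets $F$ of locally finite perimeter with $E_-\subset F\subset E_+$. For $F\in\mathcal C$, let $\mu_F$ be the perimeter measure of $F$ restricted to $\overline\Omega$. Thus $\mu_{E_\pm}=\cH^n\lfloor\Sigma_\pm$.

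\section{Relative area}\label{RelSec}
For $F\in\mathcal C$ set
$$\Arel[F]=\lim_{r\to\infty}\int\phi_r\,d(\mu_F-\mu_{E_-}).$$

\begin{prop}\label{RelProp}
The following hold.
\begin{enumerate}
\item The limit exists in $[0,\infty]$.
\item $\Arel$ is lower semicontinuous, and its sublevel sets are compact, for convergence in $L^1(\Omega)$.
\item $\Arel[F]=0$ if and only if $F$ is a minimizer, that is, $F=E_-$ or $F=E_+$.
\item $\Omega$ is connected.
\end{enumerate}
\end{prop}

Everything rests on one comparison.

\begin{lem}\label{CompLem}
Let $E,F\in\mathcal C$, where $E$ is a minimizer, and let $\zeta\geq0$ be Lipschitz with compact support. Then
$$\int\zeta\,d\mu_F\geq\int\zeta\,d\mu_E-\int_\Omega|\nabla\zeta|.$$
Only the restriction of $F$ to $\{\zeta>0\}$ is involved.
\end{lem}

\begin{proof}
For almost every $t>0$, replacing $E$ by $F$ in $\{\zeta>t\}$ gives
$$\mu_E(\{\zeta>t\})\leq\mu_F(\{\zeta>t\})+\cH^n(\Omega\cap\{\zeta=t\}).$$
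Integrate in $t$ and use the coarea formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{RelProp}]
Write $I_r=\int\phi_r\,d(\mu_F-\mu_{E_-})$. Taking $\zeta=\phi_r$, and then $\zeta=\phi_{r'}-\phi_r$ with $r'>r$, gives
$$I_r\geq-|\Omega\setminus B_r|\quad\text{and}\quad I_{r'}\geq I_r-|\Omega\setminus B_r|.$$
As $|\Omega\setminus B_r|\to0$, this proves Item (1) and shows that $\Arel[F]=\sup_r(I_r-|\Omega\setminus B_r|)$. Item (2) follows from this formula, compactness in $BV_{loc}$ and $|\Omega|<\infty$.

If $F$ is a minimizer, then Lemma \ref{CompLem}, with the roles of the two sets reversed, gives $\Arel[F]\leq0$. Conversely, let $\Arel[F]=0$ and let $F'$ be a compact modification of $F$. By (M4), passing from $F'$ to $(F'\cup E_-)\cap E_+$ does not increase perimeter, and the latter set has $\Arel\geq0$. Hence $F$ is a minimizer.

If $\Omega_1$ is a component of $\Omega$, then $\partial\Omega_1$ is a union of components of $\partial\Omega$. Therefore
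$$\Arel[E_-\cup\Omega_1]+\Arel[E_+\setminus\Omega_1]=\Arel[E_-]+\Arel[E_+]=0,$$
and Item (3) gives $\Omega_1=\Omega$.
\end{proof}

By Item (3) one may replace $E_-$ by $E_+$ in the definition of $\Arel$. Passing to complements therefore interchanges the roles of $E_-$ and $E_+$ and preserves $\Arel$. This is what we mean below by symmetry.

\section{Closed minimal hypersurfaces and a thinning of $\Omega$}\label{HorizonSec}
Here we remove the closed minimal hypersurfaces from the gap.

\begin{prop}\label{HorizonProp}
There is a compact set $T\subset\Omega$, possibly empty, so that:
\begin{enumerate}
\item $T$ is a finite disjoint union of regions $Q_S$, and $\partial T$ is a stable minimal hypersurface;
\item if $T\subset X\subset\Omega$ and $|X\setminus T|>0$, then $P(X)>P(T)$;
\item $\Omega'=\Omega\setminus T$ is connected and contains no compact minimal hypersurface.
\end{enumerate}
\end{prop}

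Let $\mathscr T$ be the family of compact sets $T\subset\Omega$ of finite perimeter whose boundary is a stable minimal hypersurface and which satisfy $P(T)\leq P(X)$ whenever $T\subset X\subset\Omega$. We include the empty set. Comparing $T$ with $T\cup(B_r(x)\cap\Omega)$ and using (M3) gives
\begin{equation}\label{AreaEqn}
P(T;B_r(x))\leq Cr^n\quad\text{for all $x\in N$ and $r\leq1$.}
\end{equation}

\begin{lem}\label{HullLem}
Let $Q_1,Q_2\subset\Omega$ be compact regions, possibly empty, bounded by minimal hypersurfaces. Among the sets $X$ with $Q_1\cup Q_2\subset X\subset\Omega$ there is one of least perimeter, and every such set belongs to $\mathscr T$.
\end{lem}

\begin{proof}
A set $X$ of least perimeter exists because $|\Omega|<\infty$. Let $Z=\sing\partial Q_1\cup\sing\partial Q_2$. Each point outside $Z$ has a ball in which $Q_1$, $Q_2$ and $E_\pm$ all minimize perimeter. If $X'$ is a modification of $X$ in this ball, then by (M4) the admissible set $((X'\cup Q_1\cup Q_2)\cap E_+)\setminus E_-$ has no more perimeter than $X'$. Thus $X$ is locally minimizing off $Z$. As $X$ satisfies \eqref{AreaEqn} and $\cH^{n-1}(Z)=0$, a cutoff argument shows that $\partial X$ is a minimal hypersurface in $N$.

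Since $\partial X$ has finite area, it is compact. By Lemma \ref{MaxLem} it is disjoint from $\partial\Omega$, whose components are non-compact. A set of finite volume with compact boundary is bounded, so $X$ is compact in $\Omega$. Finally, $\partial X$ is stable, because outward variations are admissible and the second variation takes the same value on $\xi$ and $|\xi|$.
\end{proof}

\begin{lem}\label{BoundLem}
All members of $\mathscr T$ lie in one ball $B_{R_0}$.
\end{lem}

\begin{proof}
Write $Z=\partial E_+$. If $x\in\Omega$ and $\dist(x,Z)\geq\delta$, where $\delta\leq1$, then $B_\delta(x)\setminus\overline{E_-}\subset\Omega$, and this set has volume at least $c\delta^{n+1}$ by (M3). Hence
$$\beta(r)=\sup\{\dist(x,Z):x\in\Omega\setminus B_r\}\to0\quad\text{as }r\to\infty.$$

Next we claim that, for each $r$, the union of the compact components of $Z\setminus B_r$ is bounded. Each of them meets $\partial B_r$, as $Z$ has no compact component. One that leaves $B_{r+2}$ contains a point $z\in\partial B_{r+1}$, and with it the component of $Z\cap B_1(z)$ through $z$. This has area at least $c$ by (M1), so there are only finitely many such components. The claim follows.

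Suppose now that $T_k\in\mathscr T$ and $x_k\in\partial T_k$ with $x_k\to\infty$. Choose $y_k\in Z$ with $\dist(x_k,y_k)\to0$. By the claim there are $r_k\to\infty$ so that, for large $k$, $y_k$ lies in an unbounded component $C_k$ of $Z\setminus B_{r_k}$. Choose $\delta_k\to0$ with $\delta_k>\dist(x_k,y_k)$ and $\beta(r_k/2)/\delta_k\to0$. As $C_k$ is connected and $\partial T_k$ is compact, there is a $z_k\in C_k$ with $\dist(z_k,\partial T_k)=\delta_k$.

Dilate by $\delta_k^{-1}$ about $z_k$ and pass to a subsequence. The set $E_+$ converges to a minimizer in $\Real^{n+1}$ whose boundary $Z_\infty$ contains $0$. By \eqref{AreaEqn}, $\partial T_k$ converges to a stationary integral varifold. Its support lies in $Z_\infty$ and has distance exactly $1$ from $0$. As $\reg Z_\infty$ is connected, this contradicts the constancy theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{HorizonProp}]
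Take $T_k\in\mathscr T$ whose volumes tend to the supremum over $\mathscr T$. Their perimeters are bounded, by Lemma \ref{BoundLem} and \eqref{AreaEqn}. By (M2) a subsequence of the $\partial T_k$ converges to a compact stable minimal hypersurface, possibly empty, which lies in $\Omega$ by Lemma \ref{MaxLem}. The $L^1$ limit of the $T_k$ is bounded by some of its components. Applying Lemma \ref{HullLem} to this limit gives a set $T\in\mathscr T$ of maximal volume.

If $T\subset X\subset\Omega$ and $P(X)\leq P(T)$, then $X\in\mathscr T$ by Lemma \ref{HullLem}, so $|X|=|T|$. This is Item (2).

Let $S\subset\Omega$ be a compact connected minimal hypersurface. Lemma \ref{HullLem}, applied to $T$ and $Q_S$, shows that $Q_S\subset T$. So $\Omega'$ contains no such $S$. Now let $S$ range over the components of $\partial T$. The regions $Q_S\subset T$ cannot be nested, so they are disjoint. The complement of their union is connected, unbounded and disjoint from $\partial T$, so their union is $T$. Removing them one at a time from the connected set $\Omega$ shows that $\Omega'$ is connected.
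\end{proof}

From now on let $a=P(T)$, and let $\rho=\dist(\cdot,\partial\Omega')$, regarded as a function on $\Omega'$. We have $\partial\Omega'=\Sigma_-\cup\Sigma_+\cup\partial T$. By (M2), every point of $\Omega'$ is reached by a shortest normal geodesic from a regular point of $\partial\Omega'$. The Riccati inequality along these geodesics gives
\begin{equation}\label{RiccatiEqn}
\Delta\rho\leq\kappa\rho\ \text{ as distributions,}\qquad \mathcal J_t\leq e^{\kappa t^2},
\end{equation}
where $\mathcal J_t$ is the Jacobian of the normal exponential map at distance $t$, up to the cut locus.

\section{Lower bound on the relative area}\label{LowerSec}
The sets $E_-\cup T$ and $E_+\setminus T$ both have relative area $a$. We show that each is surrounded by a wall of higher relative area, as in \cite[Section 8]{BW}. We also show that the set inside the wall may be taken to fill the far part of the gap.

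\begin{prop}\label{LowerProp}
There are a number $\eta\in(0,|\Omega'|/4)$ and smooth bounded open sets $O_\pm\subset N$ so that:
\begin{enumerate}
\item $\overline{O_-}\cap(\overline{E_-}\cup T)=\emptyset$ and $\overline{O_+}\subset E_+\setminus T$;
\item $|\Omega'\setminus O_\pm|\leq\eta/2$ and $\cH^n(\partial O_\pm\cap\partial\Omega)=0$;
\item whenever $A\subset\Omega'$ has locally finite perimeter and $\eta/2\leq|A|\leq\eta$,
$$\Arel[E_+\setminus O_-]<\Arel[E_-\cup T\cup A],\qquad \Arel[E_-\cup O_+]<\Arel[E_+\setminus(T\cup A)].$$
\end{enumerate}
\end{prop}

\begin{lem}\label{ValleyLem}
There is an $\eta_0>0$ so that $\Arel[E_-\cup T\cup A]>a$ whenever $A\subset\Omega'$ and $0<|A|\leq\eta_0$.
\end{lem}

\begin{proof}
If $T=\emptyset$, this is Item (3) of Proposition \ref{RelProp}. Otherwise let $d=\dist(\cdot,T)$ and fix $\ell>0$ with $\{d\leq2\ell\}\subset\Omega$. For $0<t<\ell$ put $Z_t=\{|d-\ell|<t\}$ and $m(t)=|A\cap Z_t|$. Suppose $F=E_-\cup T\cup A$ satisfies $\Arel[F]\leq a$.

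The set $F\setminus Z_t$ is the union of $F'=F\cap\{d\leq\ell-t\}$ and $F''=F\cap\{d\geq\ell+t\}$, which are a positive distance apart. As $T\subset F'\subset\Omega$ and $F''\in\mathcal C$, for almost every $t$ we have
\begin{equation}\label{SplitEqn}
a\leq P(F')+\Arel[F'']=\Arel[F\setminus Z_t]\leq a-P(A;Z_t)+m'(t).
\end{equation}
Thus $P(A\cap Z_t)\leq 2m'(t)$, and the isoperimetric inequality gives $m^{n/(n+1)}\leq Cm'$. If $m>0$ on $(0,\ell)$, then $|A|\geq c\ell^{n+1}$, which fails for $\eta_0$ small.

So $m(t)=0$ for all small $t$, and equality holds in \eqref{SplitEqn}. Propositions \ref{HorizonProp} and \ref{RelProp} then give $F'=T$ and $F''=E_-$. Hence $|A|=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LowerProp}]
Take $\eta<|\Omega'|/4$ so small that Lemma \ref{ValleyLem} and its symmetric version hold with $\eta_0=\eta$. By symmetry it suffices to construct $O_-$. By Item (2) of Proposition \ref{RelProp}, there is a $\delta>0$ so that $\Arel[E_-\cup T\cup A]\geq a+\delta$ for $\eta/2\leq|A|\leq\eta$.

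Let $d=\dist(\cdot,\overline{E_-}\cup T)$ and $\chi=\phi_r\min\{1,(d/t-1)_+\}$. By \eqref{RiccatiEqn} and Lemma \ref{CompLem},
\begin{align*}
\limsup_{t\to0}\left(\int_\Omega|\nabla\chi|-\int_{\Sigma_+}\chi\right)&\leq|\Omega\setminus B_r|+a+\int_{\Sigma_-}\phi_r-\int_{\Sigma_+}\phi_r\\
&\leq a+2|\Omega\setminus B_r|.
\end{align*}
Choose $r$ large and $t$ small, and mollify. This gives a smooth, compactly supported $\chi\colon N\to[0,1]$ that vanishes near $\overline{E_-}\cup T$ and satisfies
$$\int_\Omega|\nabla\chi|-\int_{\Sigma_+}\chi<a+\delta,\qquad|\Omega'\cap\{\chi<1\}|\leq\eta/2.$$
For almost every $y\in(0,1)$ the set $O=\{\chi>y\}$ is smooth, $\cH^n(\partial O\cap\partial\Omega)=0$, and
$$\Arel[E_+\setminus O]=\cH^n(\partial O\cap\Omega)-\cH^n(\Sigma_+\cap O).$$
By the coarea formula the mean of this over $y$ is less than $a+\delta$. So a suitable $y$ gives $O_-$.
\end{proof}

\section{Min-max theory on bounded domains}\label{MinMaxSec}
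Fix $R_1$ so that $B_{R_1-2}$ contains $T$ and $\overline{O_\pm}$. Given $R>R_1$, take $s>0$ so small that $h=4\kappa s\leq1$ and the sets
$$\Omega_-^s=\Omega'\cap B_{R+1}\cap\mathcal N_{3s}(\Sigma_-),\qquad\Omega_+^s=\Omega'\cap B_{R+1}\cap\mathcal N_{3s}(\Sigma_+\cup\partial T)$$
are a positive distance apart and satisfy $\Omega_\pm^s\cap\overline{O_\pm}=\emptyset$. Choose a smooth open set $D$, not necessarily connected, with
$$\{\rho\geq s/2\}\cap\overline{B_R}\subset D\Subset\Omega'\cap B_{R+s}.$$
Choose $f\in C^\infty(\overline D)$ with $|f|\leq h$, $f=\mp h$ on $\Omega_\pm^s\cap\{\rho\leq2s\}$, and $f=0$ on $\{\rho\geq3s\}$.

\begin{prop}\label{MinMaxProp}
There is a constant $\Lambda$ with the following property. Let $R>R_1$ and let $s$ be small enough, depending on $R$. Then for all small $\eps$ there is a solution $u_\eps$ of \eqref{ACEqn} on $D$, with $|u_\eps|\leq2$ and index at most one, so that:
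\begin{enumerate}
\item $|u_\eps\pm1|\leq\eps$ on $\Omega_\pm^s\cap\{\rho\leq s\}$;
\item $\limsup_{\eps\to0}\sigma^{-1}\int_De_\eps(u_\eps)\leq e^{4\kappa s^2}\cH^n\big((\Sigma_+\cup\partial T)\cap B_{R+3s}\big)+\Lambda$;
\item $u_\eps>-1+\eps^{2/3}$ somewhere in $O_-\cap\{\rho\geq s\}$, and $u_\eps<1-\eps^{2/3}$ somewhere in $O_+\cap\{\rho\geq s\}$.
\end{enumerate}
\end{prop}

\subsection{Outer barriers}
We build barriers from the distance function, as in \cite{ESS}. Let $q$ solve
$$q''=W'(q)+\eps h/2,\qquad q(0)=-1,\quad q'(0)=0.$$
Then $(q')^2=2W(q)+\eps h(q+1)$. Hence $q$ increases and reaches $1+\eps$ at a time $L=O(|\log\eps h|)$. For small $\eps$ we have $q'\leq3/4$ on $[0,L]$ and $\eps L<s$. Moreover $\int_0^L\frac12(q')^2+W(q)\to\sigma$ as $\eps\to0$, and the part of this integral where $q\leq-1+\eps^{2/3}$ tends to zero. Extend $q$ by $-1$ for $t<0$ and by $1+\eps$ for $t>L$. On $D$ define
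$$b_\pm=\pm q\left(\frac{\rho-s}{\eps}\right)\ \text{ in }\Omega_\pm^s,\qquad b_\pm=\pm(1+\eps)\ \text{ elsewhere.}$$
These functions are Lipschitz and $b_-\leq b_+$.

\begin{lem}\label{OuterLem}
In the sense of distributions,
$$\pm\left(\eps\Delta b_\pm-\eps^{-1}W'(b_\pm)+f\right)\leq-h/8.$$
Moreover, for any Borel set $Y\subset D$,
\begin{equation}\label{OuterEqn}
\limsup_{\eps\to0}\int_Ye_\eps(b_+)\leq\sigma e^{4\kappa s^2}\cH^n\big((\Sigma_+\cup\partial T)\cap\mathcal N_{2s}(Y)\big),
\end{equation}
and the same holds for $b_-$ with $\Sigma_-$ in place of $\Sigma_+\cup\partial T$.
\end{lem}

\begin{proof}
We treat $b_+$. Where $b_+=-1$ the left side is $-h$, and where $b_+=1+\eps$ it is at most $-2+h$. In between, \eqref{RiccatiEqn} bounds it by $h/2+\frac34\cdot2\kappa s-h=-h/8$. The profile is $C^1$ at $0$, and its corner at $L$ is concave and so has the favorable sign. Estimate \eqref{OuterEqn} follows by integrating along normal geodesics, using \eqref{RiccatiEqn} and $\eps^{-1}W(1+\eps)=O(\eps)$.
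\end{proof}

\subsection{An order-preserving map}
Let $\mathcal O=\{u\in L^2(D):b_-\leq u\leq b_+\}$, with the $L^2$ metric, and let $\mathcal X=b_++H^1_0(D)$. Put
$$J(u)=\int_De_\eps(u)-fu,\qquad\langle\xi,\xi'\rangle=\int_D\eps\nabla\xi\cdot\nabla\xi'+\lambda\xi\xi',\qquad\lambda=12/\eps.$$
For $u\in\mathcal O$ let $\Phi u\in\mathcal X$ solve
$$(-\eps\Delta+\lambda)\Phi u=\lambda u-\eps^{-1}W'(u)+f.$$
The right side is strictly increasing in $u\in[-2,2]$. So $\Phi$ preserves order, and $\Phi(\mathcal O)\subset\mathcal O$ by Lemma \ref{OuterLem}. Its fixed points solve \eqref{ACEqn}.

Let $C^1_0$ be the space of $C^1$ functions on $\overline D$ that vanish on $\partial D$. Write $u\ll v$ if $v-u\in C^1_0$ is positive in $D$ and has positive inward derivative on $\partial D$. This is an open condition in $C^1_0$. Then:
\begin{itemize}
\item[(a)] If $u\leq v$ in $\mathcal O$, and $u\neq v$ on each component of $D$, then $\Phi u\ll\Phi v$.
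\item[(b)] The map $u\mapsto\Phi u-\Phi b_+$ is continuous from $\mathcal O$ to $C^1_0$ and has precompact image.
\item[(c)] For $u\in\mathcal O\cap H^1$ and $\xi\in H^1_0$ we have $J'(u)\xi=\langle u-\Phi u,\xi\rangle$. If $u\in\mathcal O\cap\mathcal X$, then $J(\Phi u)\leq J(u)-\frac12\langle\Phi u-u,\Phi u-u\rangle$.
\end{itemize}
Here (a) is the Hopf lemma, (b) follows from $W^{2,p}$ estimates, and (c) follows from $W''\leq11$ on $[-2,2]$.

\subsection{Inner barriers}
Define
\begin{gather*}
w_\pm=\max\left\{-1+\eps^{2/3},\ q\left(L-\eps^{-1}\dist(\cdot,N\setminus O_\pm)\right)\right\},\\
\psi_-=\min\{b_+,w_-\},\qquad\psi_+=\max\{b_-,-w_+\}.
\end{gather*}
Thus $w_\pm=1+\eps$ outside $O_\pm$, and $\psi_\pm\in\mathcal O$. Furthermore $\psi_\mp=b_\pm$ outside $O_\mp\cap\{\rho>s\}$, and in particular near $\partial D$.

\begin{lem}\label{InnerLem}
If $s$ is small enough, and then $\eps$ is small enough, there are $v_\pm\in\mathcal O$ with $v_\mp=b_\pm$ near $\partial D$ and
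$$\psi_-\leq v_-,\qquad\Phi v_-\leq v_-,\qquad v_+\leq\psi_+,\qquad\Phi v_+\geq v_+,\qquad v_+\not\leq v_-.$$
\end{lem}

\begin{proof}
Let $v_-$ minimize $J$ among $v\in H^1(D)$ with $\psi_-\leq v\leq b_+$ and $\int_D(v-\psi_-)\leq\eta$. We claim that the last constraint is not attained. Otherwise there are $s_k\to0$ so that, for each $k$, it is attained for arbitrarily small $\eps$.

Fix an open $U$ with $\overline{O_-}\subset U\Subset B_{R_1}\setminus(\overline{E_-}\cup T)$ and $\cH^n(\partial U\cap\Sigma_+)=0$. For small $s$, the functions $v_-$ and $\psi_-$ equal $-1$ on $U\cap D\cap\{\rho\leq s\}$. Extend them by $-1$ to $U\setminus D$. They agree outside $O_-$, so
$$\int_Ue_\eps(v_-)\leq\int_Ue_\eps(\psi_-)+4h|\Omega|.$$
At almost every point, $e_\eps(\psi_-)$ equals $e_\eps(w_-)$ or $e_\eps(b_+)$. At points of $O_-$ farther than $\eps L$ from $\partial O_-$ we have $\psi_-\leq-1+\eps^{2/3}$, and these points contribute $o(1)$ to the energy. Using \eqref{OuterEqn} on the rest, we get
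\begin{align*}
\limsup_{s\to0}\limsup_{\eps\to0}\sigma^{-1}\int_Ue_\eps(\psi_-)&\leq\cH^n(\partial O_-\cap\Omega)+\cH^n(\Sigma_+\cap U\setminus O_-)\\
&=P(E_+\setminus O_-;U).
\end{align*}
Choose $\eps_k\to0$ fast enough and apply Item (1) of Theorem \ref{ACThm} to the corresponding $v_-$. Extending the limit set by $E_+$ outside $U$, we obtain a set $F$ with
$$E_+\setminus O_-\subset F\subset E_+,\qquad2|F\cap O_-|=\eta,\qquad\Arel[F]\leq\Arel[E_+\setminus O_-].$$
Then $F=E_-\cup T\cup A$ with $\eta/2\leq|A|\leq\eta$. This contradicts Proposition \ref{LowerProp} and proves the claim.

Now $\xi=(\Phi v_--v_-)_+$ lies in $H^1_0$, and $v_-+\xi\leq b_+$. By the claim, $v_-+t\xi$ is admissible for small $t>0$. So (c) gives $0\leq J'(v_-)\xi=-\langle\xi,\xi\rangle$, that is, $\Phi v_-\leq v_-$.

Let $v_+$ minimize $J$ subject to $b_-\leq v\leq\psi_+$ and $\int_D(\psi_+-v)\leq\eta$. The argument above took place in a neighborhood of $\overline{O_-}$ disjoint from $T$, so by symmetry the integral constraint is again not attained. The function $(v_+-\Phi v_+)_+$ lies in $H^1_0$ because $b_-\leq b_+$. As before, we conclude that $\Phi v_+\geq v_+$.

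Finally, $Y=O_-\cap O_+$ has compact closure in $\Omega'$ and $|Y|\geq|\Omega'|-\eta>3\eta$. For small $s$ we have $\psi_\pm\to\pm1$ on $Y$ as $\eps\to0$. Hence $\int_Y(v_+-v_-)\geq2|Y|-2\eta-o(1)>0$.
\end{proof}

\subsection{The mountain pass}

\begin{lem}\label{PassLem}
Let $\gamma$ be a path in $\mathcal O\cap\mathcal X$ from $\psi_-$ to $b_+$ that is continuous in $L^2$. Then there is a fixed point $u\in\mathcal O$ of $\Phi$, of index at most one, with
$$J(u)\leq\sup_\gamma J,\qquad u\not\leq v_-,\qquad u\not\geq v_+.$$
\end{lem}

\begin{proof}
Let $\mathcal A$ be the set of $u\in\mathcal O$ with $\Phi^ku\leq v_-$ for some $k\geq0$. Let $\mathcal B$ be the set of $u\in\mathcal O$ with $\Phi^ku\geq v_+$ for some $k\geq0$. Both inequalities persist as $k$ increases. Since $v_+\not\leq v_-$, the two sets are disjoint. Clearly $\psi_-\in\mathcal A$ and $b_+\in\mathcal B$. Also $u\in\mathcal A$ if and only if $\Phi u\in\mathcal A$, and any element of $\mathcal O$ below an element of $\mathcal A$ lies in $\mathcal A$.

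Near $\partial D$ the function $v_-=b_+$ is a strict supersolution, so $\Phi v_-\neq v_-$ on each component of $D$. By (a), $\Phi^2v_-\ll\Phi v_-$. If $\Phi^ku\leq v_-$, then $\Phi^{k+2}u\ll\Phi v_-\leq v_-$, and by (b) this remains true for nearby $u$. Hence $\mathcal A$ is open in $\mathcal O$, and in the same way so is $\mathcal B$.

Let $\mathcal S$ be the boundary of $\mathcal A$ in $\mathcal O$. It is closed, is disjoint from $\mathcal A\cup\mathcal B$, and satisfies $\Phi(\mathcal S)\subset\mathcal S$. The path $\gamma$ meets it. Take a minimizing sequence for $J$ on $\mathcal S\cap\mathcal X$ and apply $\Phi$. By (b) and (c), a subsequence converges in $H^1$ to a minimum point $u$, and $\Phi u=u$. It remains to bound the index of $u$.

Suppose the index is at least two. The first two Dirichlet eigenfunctions $\xi_1\geq0$ and $\xi_2$ lie in $C^1_0$, and $J''(u)$ is negative definite on their span. After a small perturbation we may assume $\xi_1\gg0$. As $b_\pm$ are not solutions on any open set, (a) gives $\Phi b_-\ll u\ll\Phi b_+$. So for small $t>0$ the arc
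$$u+t(-\xi_1\cos\theta+\xi_2\sin\theta),\qquad0\leq\theta\leq\pi,$$
lies in $\mathcal O\cap\mathcal X$, and $J<J(u)$ on it.

The endpoint $u+t\xi_1$ is not in $\mathcal A$, since it lies above $u$. The endpoint $u-t\xi_1$ is in $\mathcal A$. Indeed, if $u_j\in\mathcal A$ tend to $u$, then $\Phi u_j-u\to0$ in $C^1_0$, so $u-t\xi_1\leq\Phi u_j$ for large $j$. Therefore the arc meets $\mathcal S$, contradicting the minimality of $J(u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MinMaxProp}]
For $-1\leq t\leq R_1$ set
$$z_t=\max\{-1,\min\{1+\eps,(t-d_o)/\eps\}\},\qquad\gamma_t=\min\{b_+,\max\{w_-,z_t\}\}.$$
This is a path in $\mathcal O\cap\mathcal X$ from $\psi_-$ to $b_+$, and $\gamma_t=b_+$ outside $O_-$. For small $\eps$, the energies of $w_-$ and $z_t$ in $O_-$ are bounded independently of $R$, $s$, $\eps$ and $t$. For $z_t$ this follows from volume comparison. Hence
$$\int_De_\eps(\gamma_t)\leq\int_De_\eps(b_+)+\Lambda_0$$
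for a fixed $\Lambda_0$. Let $u_\eps$ be given by Lemma \ref{PassLem}.

Item (1) holds because $b_-\leq u_\eps\leq b_+$. Item (2) follows from \eqref{OuterEqn}, with $\sigma\Lambda=\Lambda_0+4|\Omega|$. Since $u_\eps\not\leq v_-$, there is a point at which $u_\eps>\psi_-$. At this point $\psi_-<b_+$, so it lies in $O_-\cap\{\rho>s\}$ and $\psi_-=w_-\geq-1+\eps^{2/3}$ there. The other half of Item (3) follows in the same way from $u_\eps\not\geq v_+$.
\end{proof}

\section{The min-max limit}\label{LimitSec}
We now let $\eps\to0$, then $s\to0$, then $R\to\infty$. When $\mu_F\leq\Vert V\Vert$, we use the open representative of $F$ for which $\partial F\cap\overline\Omega\subset\spt V$.

\begin{prop}\label{LimitProp}
There are a stationary integral varifold $V$ in $N$ supported in $\overline{\Omega'}$, and a set $F\in\mathcal C$ disjoint from $T$, so that:
\begin{enumerate}
\item $\mu_F\leq\Vert V\Vert$, and $\Arel[F]+(\Vert V\Vert-\mu_F)(N)<\infty$;
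\item $\overline{O_-}$ meets $\spt V\cup\overline F$, and $\overline{O_+}$ meets $\spt V\cup(N\setminus F)$;
\item $\spt V\cap\Omega'$ is a minimal hypersurface in $\Omega'$ of Morse index at most one.
\end{enumerate}
\end{prop}

\begin{proof}
We use only those radii $R$ for which $\cH^n(\Sigma_+\cap\partial B_R)=0$ and the bounded monotone function $r\mapsto|\Omega\cap B_r|$ has derivative at most $1$ at $R$. There are arbitrarily large ones.

\textbf{Step 1: $\eps\to0$.} Apply Theorem \ref{ACThm} to the solutions of Proposition \ref{MinMaxProp}. By Item (1) of that proposition, the limit varifold is supported in $\{\rho\geq s\}$. So it extends by zero to an integral varifold $V_{R,s}$ in $B_R$ with mean curvature at most $Cs$. Add $E_-$ and $\Omega_-^s\cap\{\rho<s\}$ to the limit set. This gives a set $F_{R,s}$ in $B_R$ that lies between $E_-$ and $E_+\setminus T$ and satisfies $\mu_{F_{R,s}}\leq\Vert V_{R,s}\Vert$.

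If $\overline{O_-}$ met neither $\spt V_{R,s}$ nor $\overline{F_{R,s}}$, then $u_\eps\to-1$ uniformly near $\overline{O_-}\cap\{\rho\geq s\}$. Then \eqref{RateEqn} would contradict Item (3) of Proposition \ref{MinMaxProp}. The same reasoning applies to $O_+$, so Item (2) holds for the pair $(V_{R,s},F_{R,s})$.

This property passes to limits. Indeed, by the monotonicity formula, a compact set that misses the support of the limit varifold has a neighborhood missing the supports of the approximating ones. The approximating characteristic functions are locally constant on that neighborhood.

\textbf{Step 2: $s\to0$.} By Allard's compactness theorem we obtain a stationary integral varifold $V_R$ in $B_R$ and a set $F_R$, with $\mu_{F_R}\leq\Vert V_R\Vert$ and
$$\Vert V_R\Vert(B_R)\leq\cH^n(\Sigma_+\cap B_R)+a+\Lambda.$$
For $r\leq R-2$, apply Lemma \ref{CompLem} to $E_+$ and $F_R$ with $\zeta=\min\{1,(R-d_o)_+/t\}-\phi_r$, and let $t\to0$. By the choice of $R$,
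$$\int_{B_R}(1-\phi_r)\,d\Vert V_R\Vert\geq\int_{\Sigma_+\cap B_R}(1-\phi_r)-1-|\Omega|.$$
Subtracting, we obtain
\begin{equation}\label{LocalEqn}
\int\phi_r\,d\Vert V_R\Vert\leq\int_{\Sigma_+}\phi_r+\Lambda',\qquad\Lambda'=a+\Lambda+1+|\Omega|.
\end{equation}

\textbf{Step 3: $R\to\infty$.} By \eqref{LocalEqn}, a subsequence of $(V_R,F_R)$ converges to a pair $(V,F)$. It satisfies Item (2), the inequality $\mu_F\leq\Vert V\Vert$, and \eqref{LocalEqn} for all $r$. Letting $r\to\infty$ in \eqref{LocalEqn} gives Item (1).

Finally, a diagonal argument exhibits $\Vert V\Vert\lfloor\Omega'$ as the limit of the normalized energy measures of solutions of index at most one. On each compact subset of $\Omega'$ their forcing terms eventually vanish. So Item (3) follows from Theorem \ref{ACThm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PassThm}]
Let $(V,F)$ be given by Proposition \ref{LimitProp} and put $\Gamma=\spt V\cap\Omega'$. By Lemma \ref{MaxLem}, $\Gamma$ is closed in $N$, and $\spt V$ is the disjoint union of $\Gamma$ and some components of $\partial\Omega'$. So $\Gamma$ is a minimal hypersurface in $N$. By Proposition \ref{HorizonProp} it has no compact component.

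On each component of $\spt V$ the multiplicity is constant, and $\mathbf 1_F$ either jumps along its whole regular part or along none of it. A non-compact component has infinite area, while $\Vert V\Vert-\mu_F$ is a finite measure. Hence \emph{every non-compact component of $\spt V$ has multiplicity one and lies in $\partial F$}.

Suppose $\Gamma=\emptyset$. As $\Omega'$ is connected, $F=E_-$ or $F=E_+\setminus T$. In the first case $\spt V\subset\Sigma_-\cup\partial T$, so $\overline{O_-}$ misses $\spt V\cup\overline F$. In the second case $\spt V\subset\Sigma_+\cup\partial T$, so $\overline{O_+}$ misses $\spt V\cup(N\setminus F)$. Both contradict Proposition \ref{LimitProp}. Thus $\Gamma\neq\emptyset$.

Let $E_0$ be the union of $F$ with those components of $T$ whose boundary lies in $\partial F$. Then $E_0\in\mathcal C$, and $\partial E_0$ is the disjoint union of $\Gamma$ and some components of $\partial E_-\cup\partial E_+$. The latter are stable and non-compact, so Items (1) and (2) of Theorem \ref{MainThm} hold. Finally $\Arel[E_0]\leq\Arel[F]<\infty$ and $E_0\neq E_\pm$. By Proposition \ref{RelProp}, $\Arel[E_0]>0$ and $E_0$ is not a minimizer.
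\end{proof}

\section{Existence of gaps and proof of the results}\label{ProofSec}
Let $M$, $\alpha$ and $N$ be as in Theorem \ref{MainThm}, and let $G$ be the deck group. It is finitely generated and abelian, and $\alpha$ embeds it as a dense subgroup of $\Real$. We take from \cite{AB,CdlL} only the existence of one $\alpha$-minimizer. It may be obtained as a sublevel set of a function $u$ of least gradient with $u\circ\tau=u+\alpha(\tau)$.

\begin{prop}\label{GapProp}
If $x\in N$ is not on the boundary of an $\alpha$-minimizer, then it lies in the gap of adjacent $\alpha$-minimizers $E_-\subset E_+$ with $E_+\subset\tau E_-$ whenever $\alpha(\tau)>0$.
\end{prop}

\begin{proof}
First, a $G$-invariant minimizer $E$ is $\emptyset$ or $N$. Otherwise $\partial E$ comes within a bounded distance of every point, so $P(E;B_{r+d})\geq c|B_r|$ for some $c,d>0$ and all $r$. Minimality gives $P(E;B_r)\leq\frac{d}{dr}|B_r|$ for almost every $r$. Thus $|B_r|$ grows exponentially, which is impossible as $G$ is abelian.

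For an $\alpha$-minimizer $E$, the set $\bigcap_\tau\tau E$ is a monotone limit of minimizers and is $G$-invariant. So it is empty, and some translate of $E$ omits $x$. Fix a positive integrable function $\varpi$ on $N$. By (M3), there is an $\alpha$-minimizer $E_-$ that maximizes $\int_E\varpi$ among those omitting $x$.

Let $\alpha(\tau)>0$. If $\tau E_-=E_-$, then every translate of $E_-$ lies in some $\tau^kE_-=E_-$, and $E_-$ would be $G$-invariant. So $\tau E_-\supsetneq E_-$, and hence $x\in\tau E_-$. It follows that the monotone limit $E^*=\bigcap_{\alpha(\tau)>0}\tau E_-$ is a minimizer whose closure contains $x$.

Every set between $E_-$ and $E^*$ is Birkhoff. So a minimizer between them is an $\alpha$-minimizer and does not have $x$ on its boundary. Among those that contain $x$, let $E_+$ minimize $\int_E\varpi$. A minimizer between $E_-$ and $E_+$ equals $E_+$ if it contains $x$, and equals $E_-$ if it does not.
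\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $E_\pm$ be given by Proposition \ref{GapProp}. The translates of $\Omega$ are pairwise disjoint, so $|\Omega|\leq|M|<\infty$. Every set between $E_-$ and $E_+$ is Birkhoff, and $N$ has bounded geometry.

Let $\vartheta\colon N\to\Real$ be a primitive of a nowhere vanishing closed form in $\alpha$. The flow of $\nabla\vartheta/|\nabla\vartheta|^2$ identifies $N$ with $\vartheta^{-1}(0)\times\Real$. The connected $n$-manifold $\vartheta^{-1}(0)$ is not compact, because $\vartheta^{-1}([-1,1])$ contains infinitely many points of a $G$-orbit. Hence $H_n(N;\mathbb Z_2)=0$, and Theorem \ref{PassThm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{TorusCor}]
Here $N=\Real^{n+1}$ and $g$ is comparable to the Euclidean metric. So the estimates in (M3) hold for all radii. The lower volume bound also holds for each component of a minimizer or of its complement, by the same comparison argument.

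Let $E$ be an $\alpha$-minimizer. We recall from \cite{CdlL} why $\partial E$ lies in a slab. The set $E$ contains a small ball and all its translates by $k\in\mathbb Z^{n+1}$ with $\omega\cdot k<0$. So $E$ occupies a fixed fraction of each unit lattice cube $K$ on which $\omega\cdot x$ is sufficiently negative. For these cubes the Poincar\'e inequality gives $|K\setminus E|\leq CP(E;K)$. If $B_r(y)$ is covered by such cubes and $y\in\partial E$, then $cr^{n+1}\leq|B_r(y)\setminus E|\leq Cr^n$, which bounds $r$. Applying this also to the complement, we see that $E$ lies between two half-spaces bounded by translates of $\omega^\perp$.

A slab has volume growth $O(r^n)$, so it contains no component of $E$ or of $N\setminus\overline E$. Hence $E_-$ and $N\setminus\overline{E_+}$ are connected, and $\partial E_0$ lies in a slab.

Each component of $\partial E_0$ separates $\Real^{n+1}$. If one of them does not separate $E_-$ from $N\setminus\overline{E_+}$, then it bounds a set $X\subset\overline\Omega$. If two of them do, then together they bound such a set $X$. In either case the symmetric difference of $E_0$ and $X$ belongs to $\mathcal C$ and has relative area $\Arel[E_0]-\cH^n(\partial X)=-\infty$. This contradicts Proposition \ref{RelProp}. So $\partial E_0$ is connected. It is therefore equal to the hypersurface $\Gamma\subset\Omega$ found in Section \ref{LimitSec}, and $\Omega$ projects injectively to $M$.
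\end{proof}

\end{document}
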